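\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\pcf}{pcf}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tp}{tp}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathscr P}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\ga}{\mathfrak a}

\begin{document}
\parindent 0pt
\parskip 3pt

\title{Super black boxes at all large regular cardinals}
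\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shelah proved the super black box (middle diamond) on
$S^\lambda_\kappa=\{\delta<\lambda\colon\cf(\delta)=\kappa\}$ for large regular
$\lambda$ which are not strongly inaccessible, and for $\kappa$ above a threshold
depending on $\lambda$. We prove it in ZFC for every regular uncountable $\kappa$
and every large enough regular $\lambda$, the strongly inaccessible ones included.
For $\kappa=\aleph_0$ we prove it when $2^\partial$ is regular for one large enough
$\partial$.

The main tool is that every regular $\lambda$ carries a partial square at every
cofinality $\sigma$ with $\sigma^+<\lambda$. This also shows that for singular
$\nu$, if $2^\nu=\nu^+$ then diamond holds on $S^{\nu^+}_{\cf(\nu)}$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}

\S0\quad Introduction, pg.~\pageref{s0}.
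\begin{enumerate}
\item[] [The earlier work, the theorems, and the results which are quoted.]
\end{enumerate}

\S1\quad Partial squares, pg.~\pageref{s1}.
\begin{enumerate}
\item[] [Coherent club guessing sequences exist on regular $\lambda$ of every kind
(Claim \ref{chain}). Diamond at successors of singulars follows.]
\end{enumerate}

\S2\quad Super black box: the cardinal $\cf(2^\partial)$, pg.~\pageref{s2}.
\begin{enumerate}
\item[] [The assumption on tree powers in \cite{Sh:775} is replaced by a Ramsey type
property of $2^\partial$ (Claim \ref{main}). This property always holds when $\kappa$
is uncountable or $2^\partial$ is regular (Claim \ref{tame}).]
\end{enumerate}

\S3\quad Upgrading to all larger cardinals, pg.~\pageref{s3}.
\begin{enumerate}
\item[] [Guessing passes from $\sigma$ to every regular $\lambda>\sigma^+$
(Claim \ref{up}), and from functions to models (Claim \ref{models}).]
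\end{enumerate}

\section{Introduction}\label{s0}

Jensen's diamond on $\lambda$ predicts all of $f\rest\delta$, and it implies
$2^{<\lambda}=\lambda$. Shelah's super black box \cite{Sh:775} predicts $f$ on a small
unbounded subset of $\delta$ only, and many instances of it are provable in ZFC. For
regular $\kappa<\lambda$ and infinite $\chi<\lambda$, its form for models is:

\begin{enumerate}
\item[$\boxplus_{\lambda,\kappa,\chi}$] there is a stationary
$S\subseteq S^\lambda_\kappa$ such that for each relational vocabulary $\tau$ with
$|\tau|\le\chi$ there are $\tau$-models $M_\delta$, $\delta\in S$, satisfying:
\begin{enumerate}
\item[(a)] the universe of $M_\delta$ includes $\chi$, is unbounded in $\delta$, and is
a subset of $\delta$ of order type $\chi\cdot\kappa$,
\item[(b)] for each $\tau$-model $M$ with universe $\lambda$, the set
$\{\delta\in S\colon M_\delta\subseteq M\}$ is stationary.
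\end{enumerate}
\end{enumerate}

Let $\mu$ be a strong limit cardinal of uncountable cofinality and let
$\chi<\mu<\lambda$. Theorem 0.1 of \cite{Sh:775} gives $\boxplus_{\lambda,\kappa,\chi}$
under two restrictions. First, $\lambda$ is not strongly inaccessible. Whether anything
of the kind holds for such $\lambda$ is Question 2.1 there. Second, $\kappa<\mu$ is above
a threshold which depends on $\lambda$, so no specific $\kappa$ is covered.

Later work addressed the second restriction. In \cite{Sh:829}, results of this kind are
obtained for all but finitely many $\kappa$. Carvalho, Inamdar and Rinot \cite{CIR}
reach $\kappa=\aleph_0$ at certain cardinals, under assumptions such as
$\beth_\omega=\aleph_\omega$. The preprint \cite{Sh:1268} states a black box for all
regular $\kappa$, where $\lambda$ has the form $\cf(2^\partial)$ and the colourings are
continuous in a sense defined there. We do not rely on it.

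We remove the first restriction, and we remove the second for every uncountable $\kappa$.

\begin{theorem}\label{A}
Assume
\begin{enumerate}
\item[(a)] $\kappa$ is regular, $\chi$ is infinite and
$\partial\ge\beth_\omega(\kappa+\chi)$,
\item[(b)] $\lambda$ is regular, and $\lambda=\cf(2^\partial)$ or
$\lambda>\cf(2^\partial)^+$,
\item[(c)] $\kappa>\aleph_0$, or $2^\partial$ is regular, or
$|\alpha|^{\aleph_0}<2^\partial$ for all $\alpha<2^\partial$.
\end{enumerate}
\underline{Then} $\boxplus_{\lambda,\kappa,\chi}$ holds, and the universe of $M_\delta$
can be taken to include a club of $\delta$. If $\lambda>\cf(2^\partial)^+$, there are
$\lambda$ pairwise disjoint such sets $S$.
\end{theorem}

\begin{conclusion}\label{B}
1) If $\mu$ is a strong limit of uncountable cofinality, \underline{then}
$\boxplus_{\lambda,\kappa,\chi}$ holds for every regular $\lambda\ge\mu$, every regular
uncountable $\kappa<\mu$ and every infinite $\chi<\mu$.

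2) In particular, a strongly inaccessible $\lambda$ satisfies
$\boxplus_{\lambda,\kappa,\chi}$ for all regular uncountable $\kappa<\lambda$ and all
infinite $\chi<\lambda$.
\end{conclusion}

Both follow from the claims in \S2 and \S3, with the terminology of Definition
\ref{ladder} below.

\begin{proof}
For Theorem \ref{A}, put $\mu=\beth_\omega(\kappa+\chi)$ and $\sigma=\cf(2^\partial)$, so
$\sigma>\partial\ge\mu$. Claims \ref{tame} and \ref{main} give $\rho<\mu$ and a coherent
$(\sigma,\kappa)$-ladder system $\bar C$ with $|C_\delta|\le\rho$, which has the
$(2^\partial,\theta)$-BB-property for all $\theta<\mu$. Take $\theta=2^{\rho+\chi}$. Using
colourings $F_\delta$ which map ${}^{C_\delta}\theta$ bijectively onto $\theta$, we get
$\diamondsuit(\bar C,\theta)$. If $\lambda>\sigma^+$, Claim \ref{up} moves this to
$\lambda$ disjoint subsets of $\lambda$. Now apply Claim \ref{models}.

For Conclusion \ref{B}, take $\partial=\beth_\omega(\kappa+\chi)$ and note that
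$(2^\partial)^+<\mu$.
\end{proof}

We have not been able to drop clause (c) of Theorem \ref{A} when $\kappa=\aleph_0$.
However, if it fails for all large $\partial$, then $2^\partial$ is singular for all large
$\partial$. In particular, the singular cardinals hypothesis then fails at every large
singular strong limit cardinal.

The upgrading in \cite[\S2]{Sh:775} uses partial squares. These were known to exist at
successors of regular cardinals \cite[\S4]{Sh:351}. At other cardinals one had
substitutes, such as the ideal $I[\lambda]$ of \cite{Sh:420}. Our starting point is that
they exist at all regular cardinals.

\begin{theorem}\label{C}
If $\sigma,\lambda$ are regular and $\sigma^+<\lambda$, \underline{then} there are
$W\subseteq\lambda$ and $\langle D_\alpha\colon\alpha\in W\rangle$ such that:
\begin{enumerate}
\item[(a)] $D_\alpha\subseteq W\cap\alpha$ is closed in $\alpha$ and
$\otp(D_\alpha)\le\sigma$,
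\item[(b)] $\beta\in D_\alpha\Rightarrow D_\beta=D_\alpha\cap\beta$,
\item[(c)] for every club $E$ of $\lambda$ there is $\delta\in W\cap E$ with
$D_\delta\subseteq E$, $\sup(D_\delta)=\delta$ and $\otp(D_\delta)=\sigma$.
\end{enumerate}
\end{theorem}

This has a consequence for the full diamond. By \cite{Sh:922}, if $\nu$ is uncountable and
$2^\nu=\nu^+$, then $\diamondsuit_S$ holds for all stationary $S\subseteq\nu^+$ disjoint
from $S^{\nu^+}_{\cf(\nu)}$. For singular $\nu$, diamond on $S^{\nu^+}_{\cf(\nu)}$ was known
under weak square and related assumptions \cite{Sh:186}, \cite{Z}, \cite{R1}. Shelah asked
whether it can fail; see \cite[Question 1]{R2}.

\begin{theorem}\label{D}
If $\nu$ is singular and $2^\nu=\nu^+$, \underline{then} $\diamondsuit_S$ holds for
$S=S^{\nu^+}_{\cf(\nu)}$.
\end{theorem}

Theorems \ref{C} and \ref{D} are proved in \S1.

\begin{definition}\label{ladder}
1) A \emph{$(\lambda,\kappa)$-ladder system} is
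$\bar C=\langle C_\delta\colon\delta\in S\rangle$, where $S\subseteq S^\lambda_\kappa$ is
stationary and $C_\delta$ is an unbounded subset of $\delta$. It is \emph{coherent}
\underline{if} each $C_\delta$ is closed in $\delta$ and
$\alpha\in C_{\delta_1}\cap C_{\delta_2}\Rightarrow
C_{\delta_1}\cap\alpha=C_{\delta_2}\cap\alpha$.

2) (\cite{Sh:775}) $\bar C$ has the \emph{$(\Upsilon,\theta)$-BB-property} \underline{if}
for all colourings $F_\delta\colon{}^{C_\delta}\Upsilon\to\theta$ there are
$c_\delta<\theta$ such that each $\eta\colon\lambda\to\Upsilon$ satisfies
$F_\delta(\eta\rest C_\delta)=c_\delta$ for stationarily many $\delta\in S$.

3) (\cite{CIR}) $\diamondsuit(\bar C,\theta)$ means that there are
$f_\delta\colon C_\delta\to\theta$ such that each $f\colon\lambda\to\theta$ extends
$f_\delta$ for stationarily many $\delta\in S$.
\end{definition}

Besides the Erd\H{o}s--Rado theorem $(2^\chi)^+\to(\chi^+)^2_\chi$, we quote three results.
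The first is the revised GCH theorem. The second is used only for $\kappa=\aleph_0$, and
the third only for Theorem \ref{D}.

\begin{fact}[\cite{Sh:460}]\label{rgch}
If $\mu>\aleph_0$ is a strong limit of cofinality $\aleph_0$ and $|X|\ge\mu$,
\underline{then} there are an infinite $\chi<\mu$ and $\cQ\subseteq[X]^{<\mu}$ of
cardinality $|X|$ such that every member of $[X]^{<\mu}$ is the union of at most $\chi$
members of $\cQ$.
\end{fact}

As $\mu$ is a strong limit, we may close $\cQ$ under subsets.

\begin{fact}[{\cite{Sh:g}; see \cite[\S3, \S5]{AM}}]\label{pcf}
Let $\ga\neq\emptyset$ be a set of regular cardinals, and let $\sigma$ be regular and
uncountable with $|\ga|<\sigma<\min(\ga)$.

1) For every cardinal $\nu$, any fewer than $\nu$ members of $\prod\ga$ have a strict
upper bound in $\prod\ga$ modulo the ideal
$J_{<\nu}[\ga]=\{\mathfrak b\subseteq\ga\colon\pcf(\mathfrak b)\subseteq\nu\}$.

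2) Fix a large regular $\Theta$ and a well ordering $<^*$ of $\mathscr H(\Theta)$. Call $N$
\emph{$\sigma$-presentable} if it is the union of an increasing continuous chain
$\langle N_i\colon i<\sigma\rangle$ of elementary submodels of
$(\mathscr H(\Theta),\in,<^*)$ of cardinality $\sigma$, with $\sigma+1\subseteq N_0$ and
$\langle N_j\colon j\le i\rangle\in N_{i+1}$. \underline{Then} the set
\[
\mathscr F_\sigma(\ga)=\{\langle\sup(N\cap\theta)\colon\theta\in\ga\rangle\colon
N\text{ is $\sigma$-presentable and }\ga\in N\}
\]
has cardinality at most $\max\pcf(\ga)$.
\end{fact}

\begin{fact}[{\cite{R1}; see \cite[\S1]{R2}}]\label{rinot}
Let $\nu$ be uncountable, $2^\nu=\nu^+$, and let
$S\subseteq\{\delta<\nu^+\colon\cf(\delta)<\nu\}$ be stationary. Assume that there are
$\mathscr A_\delta\subseteq[\delta]^{<\nu}$ with $|\mathscr A_\delta|\le\nu$ such that for
every unbounded $Z\subseteq\nu^+$, for stationarily many $\delta\in S$, some
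$A\in\mathscr A_\delta$ has $\sup(A\cap Z)=\delta$. \underline{Then} $\diamondsuit_S$ holds.
\end{fact}

\section{Partial squares}\label{s1}

For $X\subseteq\lambda$, let $\acc(X)$ be the set of nonzero $\alpha<\lambda$ with
$\alpha=\sup(X\cap\alpha)$.

\begin{definition}\label{dchain}
Let $\bar D=\langle D_\alpha\colon\alpha<\lambda\rangle$ with $D_\alpha\subseteq\alpha$. A
\emph{$\bar D$-chain of length $\gamma$} is a strictly increasing continuous sequence
$\langle\alpha_i\colon i<\gamma\rangle$ of ordinals below $\lambda$ such that
$D_{\alpha_i}=\{\alpha_j\colon j<i\}$ for every $i<\gamma$.
\end{definition}

\begin{claim}\label{chain}
Assume $\sigma$ is an infinite cardinal and $\gamma<\sigma^+<\lambda=\cf(\lambda)$.
\underline{Then} there is $\bar D$ such that every club of $\lambda$ includes a
$\bar D$-chain of length $\gamma$.
\end{claim}

When applying the claim we put $D_\alpha=\emptyset$ if $\alpha$ lies on no such chain.
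Thus always $\otp(D_\alpha)<\gamma$.

\begin{remark}
The proof combines three known devices. We drop ordinals into a decreasing sequence of
clubs, as in Shelah's club guessing \cite[III]{Sh:g}. We repeat the drop finitely many
times, as in Todor\v{c}evi\'c's walks \cite{T}. Finally we look at the first points of the
intersection of the clubs, as Gitik and Shelah do in \cite{GS}.
\end{remark}

\begin{proof}[Proof of Claim \ref{chain}]
If $\beta<\lambda$ is a limit ordinal with $\cf(\beta)\le\sigma^+$, fix
$e_\beta\colon\sigma^+\to\beta$ with unbounded range. For other $\beta$, let $e_\beta$ be
constantly $0$.

Assume that the claim fails. We choose a decreasing sequence
$\langle E_\xi\colon\xi<\sigma^+\rangle$ of clubs of $\lambda$. Let $E_0=\acc(\lambda)$,
and take intersections at limit stages. Suppose that $E_\zeta$ is defined for
$\zeta\le\xi$. For $\alpha<\lambda$, let $N^\xi_\alpha$ be the closure of $\{\alpha\}$ under
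the functions
\[
\beta\mapsto\sup(E_\zeta\cap e_\beta(\eps)),\qquad \zeta,\eps<\xi,
\]
and let $D^\xi_\alpha=N^\xi_\alpha\cap E_\xi\cap\alpha$. The sequence
$\bar D^\xi=\langle D^\xi_\alpha\colon\alpha<\lambda\rangle$ is not as required. So we can
choose a club $E_{\xi+1}\subseteq\acc(E_\xi)$ which includes no $\bar D^\xi$-chain of length
$\gamma$.

Note that $|N^\xi_\alpha|\le\sigma$, and that $N^\xi_\alpha$ is increasing and continuous in
$\xi$. Put $N_\alpha=\bigcup_{\xi<\sigma^+}N^\xi_\alpha$. As $\sigma^+<\lambda$, the set
$E=\bigcap_{\xi<\sigma^+}E_\xi$ is a club. Let $\langle\alpha_i\colon i<\gamma\rangle$ list
the \emph{first} $\gamma$ members of $E$ in increasing order.

\begin{enumerate}
\item[$(*)_1$] $\cf(\alpha_i)\le\sigma^+$ for $i<\gamma$.
\end{enumerate}

[Why? Each $E_\xi\cap\alpha_i$ is a club of $\alpha_i$, since $\alpha_i\in E_{\xi+1}$. If
$\cf(\alpha_i)>\sigma^+$, then $E\cap\alpha_i$ is a club of $\alpha_i$ too. But its order
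type is $i<\sigma^+$.]

\begin{enumerate}
\item[$(*)_2$] If $j\le i<\gamma$ then $\alpha_j\in N_{\alpha_i}$.
\end{enumerate}

[Why? Use induction on $i$; we may assume $j<i$. By $(*)_1$ there is $\eps$ with
$\alpha_j<e_{\alpha_i}(\eps)<\alpha_i$. The ordinal
$\sup(E_\zeta\cap e_{\alpha_i}(\eps))$ belongs to $E_\zeta\cap[\alpha_j,\alpha_i)$ and does
not increase with $\zeta$. So it is eventually constant, and its final value is in $E$.
This value is therefore $\alpha_k$ for some $k\in[j,i)$. Now $\alpha_k\in N_{\alpha_i}$,
hence $N_{\alpha_k}\subseteq N_{\alpha_i}$. By the induction hypothesis
$\alpha_j\in N_{\alpha_k}$.]

\begin{enumerate}
\item[$(*)_3$] For a club of $\xi<\sigma^+$, we have
$N^\xi_{\alpha_i}\cap E_\xi\subseteq E$ for all $i<\gamma$.
\end{enumerate}

[Why? The set $\bigcup_{i<\gamma}N^\xi_{\alpha_i}\setminus E$ has at most $\sigma$ members.
So it is disjoint from $E_{g(\xi)}$ for some $g(\xi)<\sigma^+$. Every limit ordinal closed
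under $g$ is as required.]

There are at most $\sigma$ pairs $(j,i)$ in $(*)_2$. So for a large enough $\xi$ as in
$(*)_3$, we have $D^\xi_{\alpha_i}=E\cap\alpha_i=\{\alpha_j\colon j<i\}$ for all $i<\gamma$.
Then $\langle\alpha_i\colon i<\gamma\rangle$ is a $\bar D^\xi$-chain included in
$E_{\xi+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Apply Claim \ref{chain} with $\gamma=\sigma+1$. Let $W$ be the set of ordinals which lie on
a $\bar D$-chain of this length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\kappa=\cf(\nu)$ and $\lambda=\nu^+$, so $\kappa^{++}<\lambda$. Take $\bar D$ from
Claim \ref{chain} with $\gamma=\sigma=\kappa^+$. Fix cardinals $\nu_\eps<\nu$, for
$\eps<\kappa$, with supremum $\nu$. Write each $\beta<\lambda$ as
$\bigcup_{\eps<\kappa}w_{\beta,\eps}$ with $|w_{\beta,\eps}|\le\nu_\eps$. For
$\delta\in S^\lambda_\kappa$ put
\[
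A_{\delta,\eps}=\bigcup_{\beta\in D_\delta}w_{\beta,\eps},\qquad
\mathscr A_\delta=\{A_{\delta,\eps}\colon\eps<\kappa\}\subseteq[\delta]^{<\nu}.
\]

Let $Z\subseteq\lambda$ be unbounded and let $E$ be a club. Take a $\bar D$-chain
$\langle\alpha_j\colon j<\kappa^+\rangle$ in $E\cap\acc(Z)$. For each $j$ choose
$\eps(j)<\kappa$ such that $w_{\alpha_{j+1},\eps(j)}$ meets $Z\setminus\alpha_j$. There is
$u\subseteq\kappa^+$ of order type $\kappa$ on which $\eps(j)$ has a constant value $\eps$.
Let $\delta=\alpha_{\sup(u)}$. Then $\delta\in E\cap S^\lambda_\kappa$, and
$\alpha_{j+1}\in D_\delta$ for $j\in u$. Hence $\sup(A_{\delta,\eps}\cap Z)=\delta$, and
Fact \ref{rinot} applies.
\end{proof}

\section{Super black box: the cardinal $\cf(2^\partial)$}\label{s2}

Throughout this section, $\kappa$ is regular and $\mu>\kappa$ is a strong limit cardinal of
cofinality $\aleph_0$. If the domain of a function $q$ is a set of ordinals, let $q^\circ$
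be $q$ reindexed by the order type of its domain. We write $\bar a[u]$ for
$(\bar a\rest u)^\circ$. For sequences of the same length, $\bar a<\bar b$ means that
$a_j<b_j$ for all $j$.

The proof of \cite[Claim 1.10]{Sh:775} needs fewer than $2^\partial$ candidates for
$\eta\rest C_\delta$. It gets them by assuming that small trees have fewer than $2^\partial$
branches of length $\kappa$. With Claim \ref{chain} we can work inside a long chain, and it
is enough to succeed at one of its points. This leads to the following weaker demand.

\begin{definition}\label{dtame}
A cardinal $\nu$ with $\cf(\nu)>\mu$ is \emph{tame} (for $\kappa$ and $\mu$) \underline{if}
there are an infinite $\chi<\mu$ and a function $\cP$ such that:
\begin{enumerate}
\item[(a)] for $\bar b\in{}^\kappa\nu$, $\cP(\bar b)$ is a subset of ${}^\kappa\nu$ of
cardinality $<\nu$,
\item[(b)] if $\rho<\mu$ and $\bar a<\bar b$ are in ${}^\rho\nu$, \underline{then} there is
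$d\colon[\rho]^2\to\chi$ such that $\bar a[u]\in\cP(\bar b[u])$ for every $d$-homogeneous
$u\subseteq\rho$ of order type $\kappa$.
\end{enumerate}
\end{definition}

A colouring of points can serve in clause (b): give each pair the colour of its smaller
member, and recall that $u$ has no last member.

\begin{claim}[Main claim]\label{main}
Assume $\partial\ge\mu$, $2^\partial$ is tame and $\sigma=\cf(2^\partial)$. \underline{Then}
there are $\rho<\mu$ and a coherent $(\sigma,\kappa)$-ladder system $\bar C$, with
$\otp(C_\delta)<\rho$ for all $\delta$, which has the $(2^\partial,\theta)$-{\rm BB}-property
for every $\theta\in[2,\mu)$.
\end{claim}

\begin{claim}\label{tame}
A cardinal $\nu$ with $\cf(\nu)>\mu$ is tame \underline{if} one of the following holds:
\begin{enumerate}
\item[(a)] $\kappa>\aleph_0$,
\item[(b)] $\nu$ is regular,
\item[(c)] $|\alpha|^{\aleph_0}<\nu$ for all $\alpha<\nu$.
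\end{enumerate}
\end{claim}

\begin{remark}
1) The BB-property survives shrinking each $C_\delta$ to a club of order type $\kappa$. So
for uncountable $\kappa$ we get the super black box on $\cf(2^\partial)$ with such clubs.
It applies to all colourings, with no continuity requirement.

2) The way we reduce fewer than $2^\partial$ candidates to a single guess is Shelah's
\cite[Claims 1.10, 1.11]{Sh:775}; see also \cite[\S2]{CIR}. This covers the next claim and
the last step in the proof of Claim \ref{main}. Definition \ref{dtame} and the induction in
Claim \ref{tame} are in the spirit of \cite{Sh:829}. What lets us avoid exceptional
cofinalities is that $\cP$ may depend on the whole sequence $\bar b[u]$.
\end{remark}

\begin{claim}\label{sep}
If $2\le\theta<\mu\le\partial$ and $X\subseteq{}^\partial\theta$ has cardinality
$<2^\partial$, \underline{then} some $g\in{}^\partial\theta$ agrees with each $x\in X$ at some
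point.
\end{claim}

\begin{proof}
Apply Fact \ref{rgch} to $\partial$, getting $\chi$ and $\cQ$. Let $R$ be the set of pairs
$(w,\pi)$ where $w\in\cQ$ and $\pi$ maps the power set of $w$ into $\theta$. Then
$|R|=\partial$, and we identify $R$ with $\partial$. For $A\subseteq\partial$ define
$g_A(w,\pi)=\pi(A\cap w)$. As $|X|\cdot\theta^\chi<2^\partial$, it is enough to show that for
each $x$, at most $\theta^\chi$ sets $A$ have $g_A$ everywhere different from $x$.

So consider $(\theta^\chi)^+$ distinct sets $A$. They have distinct traces on some
$v\in[\partial]^{<\mu}$. Write $v=\bigcup_{i<\chi}w_i$ with $w_i\in\cQ$. On some $w_i$ there
are at least $\theta$ traces, for otherwise there would be at most $\theta^\chi$ on $v$.
Choose $\pi$ mapping these traces onto $\theta$. Then $g_A(w_i,\pi)=x(w_i,\pi)$ for one of
our sets $A$.
\end{proof}

\begin{proof}[Proof of Claim \ref{main}]
Let $\nu=2^\partial$, and let $\chi\ge\kappa$ and $\cP$ witness that $\nu$ is tame. Put
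$\rho=(2^\chi)^+$. Then $\rho^+<\mu<\sigma$, so Claim \ref{chain} gives
$\bar D=\langle D_\alpha\colon\alpha<\sigma\rangle$ with a chain of length $\rho$ in every
club of $\sigma$. Let $S$ consist of all $\alpha_i$, where
$\langle\alpha_j\colon j<\rho\rangle$ is a $\bar D$-chain and $i\in S^\rho_\kappa$. Put
$C_\delta=D_\delta$ for $\delta\in S$. This is a coherent $(\sigma,\kappa)$-ladder system.

Let $Z={}^\partial\nu$, so $|Z|^\rho=\nu$. Fix an injection $\cd$ from
$\bigcup_{\alpha<\sigma}{}^{D_\alpha}Z$ into $\nu$, and an increasing
$h\colon\sigma\to\nu$ with unbounded range. Given $\delta\in S$, list $C_\delta$ in increasing
order as $\langle\alpha_j\colon j<i\rangle$. Let $\mathscr W_\delta$ be the set of
$\eta\colon C_\delta\to Z$ such that for some unbounded $u\subseteq i$ of order type $\kappa$,
\[
\langle\cd(\eta\rest D_{\alpha_j})\colon j\in u\rangle^\circ\in
\cP\bigl(\langle h(\alpha_{j+1})\colon j\in u\rangle^\circ\bigr).
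\]

\begin{enumerate}
\item[$(*)_1$] $|\mathscr W_\delta|<\nu$.
\end{enumerate}

[Why? The sequence on the left determines $\eta$, because
$C_\delta=\bigcup_{j\in u}D_{\alpha_j}$. The number of sets $u$ is at most
$2^\rho<\cf(\nu)$.]

\begin{enumerate}
\item[$(*)_2$] For every $\eta\colon\sigma\to Z$ and club $E$ of $\sigma$ there is
$\delta\in S\cap E$ with $\eta\rest C_\delta\in\mathscr W_\delta$.
\end{enumerate}

[Why? Shrink $E$ so that $\cd(\eta\rest D_\alpha)<h(\beta)$ whenever $\alpha<\beta\in E$. Take
a $\bar D$-chain $\langle\alpha_j\colon j<\rho\rangle$ in $E$. Put
$a_j=\cd(\eta\rest D_{\alpha_j})$ and $b_j=h(\alpha_{j+1})$. Then $\bar a<\bar b$, so there is
$d$ as in Definition \ref{dtame}(b). By the Erd\H{o}s--Rado theorem there is a
$d$-homogeneous $u$ of order type $\kappa$. Take $\delta=\alpha_{\sup(u)}$.]

Now let colourings $F_\delta\colon{}^{C_\delta}\nu\to\theta$ be given. For
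$\eta\in\mathscr W_\delta$ define $x_\eta\in{}^\partial\theta$ by
\[
x_\eta(\eps)=F_\delta(\langle\eta(\alpha)(\eps)\colon\alpha\in C_\delta\rangle).
\]
By $(*)_1$ and Claim \ref{sep}, some $g_\delta\in{}^\partial\theta$ agrees somewhere with each
of these $x_\eta$.

We show that for some $\eps<\partial$ the guesses $c_\delta=g_\delta(\eps)$ are as required.
Otherwise, for each $\eps$ there are $\eta_\eps\colon\sigma\to\nu$ and a club $E_\eps$ such that
$F_\delta(\eta_\eps\rest C_\delta)\ne g_\delta(\eps)$ for all $\delta\in S\cap E_\eps$. Put
$\eta(\alpha)=\langle\eta_\eps(\alpha)\colon\eps<\partial\rangle$. As $\partial<\sigma$, by
$(*)_2$ there is $\delta\in S\cap\bigcap_\eps E_\eps$ with
$\eta\rest C_\delta\in\mathscr W_\delta$. Then $g_\delta$ differs everywhere from
$x_{\eta\rest C_\delta}$, contrary to its choice.
\end{proof}

It remains to prove Claim \ref{tame}. We use Fact \ref{rgch} in the following form.

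\begin{observation}\label{Q}
If $\cf(\nu)>\mu$, \underline{then} there are an infinite $\chi<\mu$ and a
$\subseteq$-increasing sequence $\langle\cQ_\alpha\colon\alpha<\nu\rangle$ such that:
\begin{enumerate}
\item[(a)] $\cQ_\alpha$ is a nonempty set of fewer than $\nu$ partial functions from $\mu$ to
$\nu$, closed under restrictions,
\item[(b)] every partial function from $\mu$ to $\alpha$ of cardinality $<\mu$ is the union of
at most $\chi$ members of $\cQ_\alpha$.
\end{enumerate}
\end{observation}

\begin{proof}
For $\beta\in[\mu,\nu)$, apply Fact \ref{rgch} to $\mu\times\beta$. This gives $\chi_\beta$ and a
family closed under subsets. Let $\cQ'_\beta$ consist of the functions in that family. As
$\cf(\nu)>\mu$, the cardinal $\chi_\beta$ has a constant value $\chi$ on an unbounded
$Y\subseteq\nu$. Put
$\cQ_\alpha=\bigcup\{\cQ'_\beta\colon\beta\in Y,\ \beta\le\min(Y\setminus\alpha)\}$.
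\end{proof}

\begin{proof}[Proof of Claim \ref{tame}]
We use induction on $\nu$. Take $\chi$ and $\cQ_\alpha$ from Observation \ref{Q}, and put
$\cQ^\circ_\alpha=\{q^\circ\colon q\in\cQ_\alpha\}$. Two functions on a set $B\subseteq\kappa$ are
\emph{eventually different} if they agree only on a bounded subset of $\kappa$. Cases 1--3
cover $\kappa>\aleph_0$. For $\kappa=\aleph_0$, Cases 1 and 4 cover clause (b), and Case 2
covers clause (c).

\underline{Case 1}: $\nu=\nu_0^+$.

For $b<\nu$ fix an injection $e_b\colon b\to\nu_0$. Let $\cP(\bar b)$ be the set of
$\bar a<\bar b$ such that $\langle e_{b_j}(a_j)\colon j<\kappa\rangle\in\cQ^\circ_{\nu_0}$. It has
cardinality $<\nu$. Given $\bar a<\bar b$ of length $\rho$, write
$\langle e_{b_j}(a_j)\colon j<\rho\rangle$ as a union of at most $\chi$ members of $\cQ_{\nu_0}$.
Colour $j$ by the index of a member whose domain contains it.

\underline{Case 2}: for no $\alpha<\nu$ are there $\nu$ pairwise eventually different functions
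from $\kappa$ to $\alpha$.

For $\bar b\in{}^\kappa\nu$, let $\beta=\sup_j b_j<\nu$. Let $\cP(\bar b)$ be the set of
$\bar a\in{}^\kappa\nu$ all of whose proper initial segments are in $\cQ^\circ_\beta$. For distinct
such $\bar a$, the functions $i\mapsto\bar a\rest i$ from $\kappa$ to $\cQ^\circ_\beta$ are
eventually different. Hence $|\cP(\bar b)|<\nu$.

Let $\bar a<\bar b$ have length $\rho$. For each $k<\rho$, write
\[
\bar a\rest\{j<k\colon b_j\le b_k\}=\bigcup_{\iota<\chi}q_{k,\iota},\qquad
q_{k,\iota}\in\cQ_{b_k}.
\]
For $j<k$ with $b_j\le b_k$, let $d\{j,k\}$ be the least $\iota$ such that $j$ is in the domain
of $q_{k,\iota}$. Give all other pairs one additional colour. An infinite homogeneous set $u$
cannot have the additional colour, as the ordinals are well ordered. So
$\bar a\rest(u\cap k)\in\cQ_{b_k}$ for every $k\in u$. If $\otp(u)=\kappa$, this gives
$\bar a[u]\in\cP(\bar b[u])$.

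\underline{Case 3}: $\kappa>\aleph_0$ and the previous cases fail.

For $B\subseteq\kappa$, call $h\colon B\to\nu$ \emph{large} if there is a sequence of length $\nu$
of pairwise eventually different members of $\prod_{\eps\in B}h(\eps)$. As Case 2 fails, there is
a large function with domain $\kappa$. Eventual strict domination is well founded, since
$\cf(\kappa)>\aleph_0$. So we can choose a large $\langle\nu_\eps\colon\eps<\kappa\rangle$ which is
minimal for it. Replacing $\nu_\eps$ by $|\nu_\eps|$, we may assume that each $\nu_\eps$ is a
cardinal. Let $\langle s_\zeta\colon\zeta<\nu\rangle$ witness largeness.

Let $J$ be the family of $B\subseteq\kappa$ for which some large $h\colon B\to\nu$ satisfies
$h(\eps)<\nu_\eps$ outside a bounded subset of $\kappa$. Then $J$ contains the bounded sets and is
closed under subsets. It is closed under countable unions: make the sets disjoint and take
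unions of the witnesses. By minimality, $\kappa\notin J$.

\begin{enumerate}
\item[$(*)_1$] $\{\eps\colon\cf(\nu_\eps)\le\mu\}\in J$.
\end{enumerate}

[Why? Only boundedly many $\nu_\eps$ are finite, because $2^\kappa<\nu$. Write $\mu=\sup_n\mu_n$
with $\mu_n<\mu$ infinite, and put $B_n=\{\eps\colon\aleph_0\le\cf(\nu_\eps)\le\mu_n\}$. As $\mu$ is
singular, it suffices to show that $B_n\in J$. There are at most $\mu_n^\kappa<\cf(\nu)$ members of
$\prod_{\eps\in B_n}\nu_\eps$ such that every member of this product is everywhere strictly below one
of them. So one of them is above $s_\zeta\rest B_n$ for $\nu$ many $\zeta$, and is therefore large.]

By the induction hypothesis, each $\nu_\eps$ of cofinality $>\mu$ is tame, with witnesses
$\chi_\eps$ and $\cP_\eps$. By $(*)_1$ and closure under countable unions, there are $n<\omega$ and
$B^*\notin J$ such that $\cf(\nu_\eps)>\mu$ and $\chi_\eps\le\mu_n$ for all $\eps\in B^*$.

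\begin{enumerate}
\item[$(*)_2$] For every $b<\nu$ there are $B(b)\subseteq B^*$ not in $J$ and
$t_b\in\prod_{\eps\in B^*}\nu_\eps$ such that for at least $|b|$ many $\zeta$, we have $s_\zeta<t_b$
everywhere on $B(b)$.
\end{enumerate}

[Why? Let $\Lambda=(|b|+\mu)^+$. As Case 1 fails, $\Lambda<\nu$. Since $2^\kappa<\Lambda$, it is
enough to find $t$ such that $\{\eps\in B^*\colon s_\zeta(\eps)<t(\eps)\}\notin J$ for $\Lambda$ many
$\zeta$. Try $t=s_\xi+1$ for each $\xi<\Lambda$. If all of these fail, there is $\zeta<\nu$ such that
$\{\eps\in B^*\colon s_\zeta(\eps)\le s_\xi(\eps)\}\in J$ for every $\xi<\Lambda$. Then $t=s_\zeta$
succeeds.]

For each $b$, choose distinct functions $s^b_a$, for $a<b$, among the $s_\zeta$ given by $(*)_2$.
For $\bar a<\bar b$ of any length and $\eps\in B^*$, define sequences $\bar a^\eps<\bar b^\eps$ in
$\nu_\eps$ by
\[
(a^\eps_j,b^\eps_j)=
\begin{cases}
\bigl(s^{b_j}_{a_j}(\eps),\,t_{b_j}(\eps)\bigr)&\text{if }\eps\in B(b_j),\\
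(0,1)&\text{otherwise.}
\end{cases}
\]
Note that $\bar b^\eps$ does not depend on $\bar a$.

Let $\bar b\in{}^\kappa\nu$. If the sets $B(b_j)$ are not all equal, put $\cP(\bar b)=\emptyset$. If
they are all equal to $B$, put
\[
\cP(\bar b)=\{\bar a<\bar b\colon\bar a^\eps\in\cP_\eps(\bar b^\eps)\text{ for all }\eps\in B\}.
\]
For distinct $\bar a\in\cP(\bar b)$, the functions $\eps\mapsto\bar a^\eps$ on $B$ are eventually
different. If there were $\nu$ of them, the function $\eps\mapsto|\cP_\eps(\bar b^\eps)|<\nu_\eps$ on
$B$ would be large. This contradicts $B\notin J$, so $|\cP(\bar b)|<\nu$.

Finally, let $\bar a<\bar b$ have length $\rho$. For $\eps\in B^*$, let
$d_\eps\colon[\rho]^2\to\chi_\eps$ be given by the tameness of $\nu_\eps$, applied to
$\bar a^\eps<\bar b^\eps$. For $j<k$ put
\[
d\{j,k\}=\bigl(B(b_j),\langle d_\eps\{j,k\}\colon\eps\in B^*\rangle\bigr).
\]
This uses at most $\mu_n^\kappa<\mu$ colours. Every homogeneous $u$ of order type $\kappa$ satisfies
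$\bar a[u]\in\cP(\bar b[u])$.

\underline{Case 4}: $\kappa=\aleph_0$ and $\nu$ is a regular limit cardinal.

Here $\mu^+<\nu$. We first show:

\begin{enumerate}
\item[$(*)_3$] Every set $\ga$ of fewer than $\mu$ regular cardinals from $(\mu^+,\nu)$ is the union
of at most $\chi$ members of $J_{<\nu}[\ga]$.
\end{enumerate}

[Why? Let $\alpha=\sup(\ga)<\nu$. Enumerating $\ga$, regard members of $\prod\ga$ as partial functions
from $\mu$ to $\alpha$. Consider those $q\in\cQ_\alpha$ which extend to members of $\prod\ga$, and
extend them by zeros. By Fact \ref{pcf}(1), some $g\in\prod\ga$ is strictly above all of them modulo
$J_{<\nu}[\ga]$. Now $g$ is the union of at most $\chi$ such functions $q$. Each of these agrees with
$g$ on its domain, so that domain is in $J_{<\nu}[\ga]$.]

For $0<b<\nu$ fix an increasing $e_b\colon\cf(b)\to b$ with cofinal range. For successor $b$ this
means $\cf(b)=1$ and $e_b(0)=b-1$. Let $\bar b\in{}^\omega\nu$. If some $b_j$ is $0$, put
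$\mathscr R(\bar b)=\emptyset$. Otherwise, let $\ga=\{\cf(b_j)\colon j<\omega\}$, and let
$\mathscr R(\bar b)$ consist of the sequences $\langle e_{b_j}(\xi_j)\colon j<\omega\rangle$, where
$\bar\xi\in\prod_j\cf(b_j)$ satisfies one of:
\begin{enumerate}
\item[$(\alpha)$] $\bar\xi\in\cQ^\circ_{\mu^+}$,
\item[$(\beta)$] $\min(\ga)>\mu^+$, $\max\pcf(\ga)<\nu$, and for some $g\in\mathscr F_{\mu^+}(\ga)$ we
have $\xi_j=g(\cf(b_j))$ for all $j$.
\end{enumerate}
By Fact \ref{pcf}(2), $|\mathscr R(\bar b)|<\nu$. Let $\cP(\bar b)$ be the set of sequences reached from
$\bar b$ by finitely many applications of $\mathscr R$. As $\nu$ is regular, $|\cP(\bar b)|<\nu$.

Let $\bar a<\bar b$ have length $\rho$. We define $\bar b^\ell$ by induction on $\ell<\omega$, with
$\bar b^0=\bar b$ and $a_j\le b^\ell_j$ for all $j$. Let $w_\ell=\{j\colon a_j<b^\ell_j\}$. For
$j\notin w_\ell$ put $b^{\ell+1}_j=a_j$. For $j\in w_\ell$, let $\theta_j=\cf(b^\ell_j)$ and choose
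$\zeta_j<\theta_j$ with $e_{b^\ell_j}(\zeta_j)\ge a_j$. Let $\ga_\ell$ be the set of those $\theta_j$
which exceed $\mu^+$. Take a $\mu^+$-presentable $N$ which has all the $\zeta_j$ and all subsets of
$\ga_\ell$ as members. For $j\in w_\ell$ put
\[
\xi_j=\begin{cases}\zeta_j&\text{if }\theta_j\le\mu^+,\\
\sup(N\cap\theta_j)&\text{if }\theta_j>\mu^+,\end{cases}
\qquad b^{\ell+1}_j=e_{b^\ell_j}(\xi_j).
\]
Then $\zeta_j\le\xi_j<\theta_j$, so $a_j\le b^{\ell+1}_j<b^\ell_j$.

By Observation \ref{Q} and $(*)_3$, we can partition $w_\ell$ into at most $\chi$ pieces $w$ of two
kinds. In the first, $\bar\xi\rest w\in\cQ_{\mu^+}$. In the second,
$\{\theta_j\colon j\in w\}\in J_{<\nu}[\ga_\ell]$. If $u$ has order type $\omega$ and is included in one
piece, then $\bar b^{\ell+1}[u]\in\mathscr R(\bar b^\ell[u])$, by $(\alpha)$ or $(\beta)$ respectively.

For each $j$ there is a first $k(j)<\omega$ with $j\notin w_{k(j)}$. Colour $j$ by the finite sequence of
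the indices of its pieces in $w_\ell$, for $\ell<k(j)$. This uses $\chi$ colours. Suppose that $u$ has
order type $\omega$ and a constant colour, of length $k$. Then
$\bar a[u]=\bar b^k[u]\in\cP(\bar b[u])$.
\end{proof}

\section{Upgrading to all larger cardinals}\label{s3}

Copying a guessing sequence along a partial square is the method of \cite[Claim 2.2]{Sh:775}.
By Claim \ref{chain}, it now applies to regular cardinals of every kind.

\begin{claim}\label{up}
Assume
\begin{enumerate}
\item[(a)] $\kappa<\sigma$ and $\lambda$ are regular, and $\sigma^+<\lambda$,
\item[(b)] $\bar C=\langle C_i\colon i\in S\rangle$ is a $(\sigma,\kappa)$-ladder system and
$\diamondsuit(\bar C,\theta)$ holds.
\end{enumerate}
\underline{Then} there is a $(\lambda,\kappa)$-ladder system
$\bar C'=\langle C'_\delta\colon\delta\in S'\rangle$ such that:
\begin{enumerate}
\item[$(\alpha)$] each $C'_\delta$ has the order type of some $C_i$, and if $\bar C$ is coherent then so
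is $\bar C'$,
\item[$(\beta)$] $\diamondsuit(\bar C'\rest S'',\theta)$ holds for each of $\lambda$ pairwise disjoint
sets $S''\subseteq S'$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\langle f_i\colon i\in S\rangle$ witness $\diamondsuit(\bar C,\theta)$. Take $\bar D$ from Claim
\ref{chain} with $\gamma=\sigma$. For each $\bar D$-chain $\langle\alpha_j\colon j<\sigma\rangle$ and each
$i\in S$, put $\delta=\alpha_i$ into $S'$ and define
\[
C'_\delta=\{\alpha_j\colon j\in C_i\},\qquad f'_\delta(\alpha_j)=f_i(j).
\]
This does not depend on the chain, since $\langle\alpha_j\colon j<i\rangle$ is the increasing enumeration
of $D_\delta$. By continuity, $\cf(\delta)=\kappa$ and $C'_\delta$ is unbounded in $\delta$. It is closed
if $C_i$ is. Two chains through an ordinal $\alpha$ reach it at the same index and agree below it. So
coherence is preserved, and $(\alpha)$ holds.

Call $\beta<\lambda$ a \emph{root} if for every club $E$ there is a $\bar D$-chain
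$\langle\alpha_j\colon j<\sigma\rangle$ with $\alpha_0=\beta$ and $\alpha_j\in E$ for all $j>0$. For each
$\beta$ which is not a root, choose a club witnessing this. Any chain in the diagonal intersection of
these clubs begins with a root. Such chains exist above every ordinal below $\lambda$, so there are
$\lambda$ roots.

The sets $S'_\beta=\{\delta\in S'\colon\min(D_\delta)=\beta\}$ are pairwise disjoint. Let $\beta$ be a
root, let $f\colon\lambda\to\theta$, and let $E$ be a club. Take a chain as in the definition of a root.
The function $j\mapsto f(\alpha_j)$ on $\sigma$ extends $f_i$ for some $i\in S$. Then
$\delta=\alpha_i$ belongs to $S'_\beta\cap E$, and $f'_\delta\subseteq f$.
\end{proof}

The next claim is a version of the coding used in \cite[\S1]{Sh:775}.

\begin{claim}\label{models}
Assume $\bar C=\langle C_\delta\colon\delta\in S\rangle$ is a coherent $(\lambda,\kappa)$-ladder system,
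$|C_\delta|\le\rho$ for all $\delta$, $\aleph_0\le\chi<\lambda$, and $\diamondsuit(\bar C,2^{\rho+\chi})$
holds. \underline{Then} the intersection of $S$ with some club witnesses $\boxplus_{\lambda,\kappa,\chi}$,
with the universe of $M_\delta$ including a club of $\delta$.
\end{claim}

\begin{proof}
Intersecting $S$ with a club, assume that $\chi\cdot\delta=\delta$ for $\delta\in S$. For
$A\subseteq\lambda$ put
\[
U(A)=\{\chi\cdot\beta+\iota\colon\beta\in A\cup\{0\},\ \iota<\chi\}.
\]
Choose a club $A_\delta\subseteq C_\delta$ of $\delta$ of order type $\kappa$. Then $U(A_\delta)$ is a
subset of $\delta$ of order type $\chi\cdot\kappa$. It includes $\chi$ and the club
$\{\chi\cdot\beta\colon\beta\in A_\delta\}$. For $\alpha\in C_\delta$, put
$U_\alpha=U(C_\delta\cap\alpha)$. By coherence this does not depend on $\delta$.

Fix $\tau$. If the universe of a $\tau$-model $N$ is a set of at most $\rho+\chi$ ordinals, let $\tp(N)$
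be the copy of $N$ on the order type of that set. There are at most $2^{\rho+\chi}$ such copies, and we
identify them with ordinals below $2^{\rho+\chi}$.

Let $\langle f_\delta\colon\delta\in S\rangle$ witness $\diamondsuit(\bar C,2^{\rho+\chi})$. The set
$U(C_\delta)$ is the increasing union of the $U_\alpha$, for $\alpha\in C_\delta$. So there is at most one
$\tau$-model $N_\delta$ with this universe such that $\tp(N_\delta\rest U_\alpha)=f_\delta(\alpha)$ for all
$\alpha\in C_\delta$. If there is none, let $N_\delta$ be any $\tau$-model with this universe. Put
$M_\delta=N_\delta\rest U(A_\delta)$.

Given a $\tau$-model $M$ with universe $\lambda$, let $f(\alpha)=\tp(M\rest U_\alpha)$ when $U_\alpha$ is
defined, and $f(\alpha)=0$ otherwise. Whenever $f_\delta\subseteq f$ we have
$N_\delta=M\rest U(C_\delta)$, and so $M_\delta\subseteq M$.
\end{proof}

\begin{remark}\label{elem}
It is asked in \cite[\S0]{Sh:775} whether one can have $M_\delta\prec M$. This cannot be proved in the
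generality of Conclusion \ref{B}. Let $\lambda$ be strongly inaccessible, and let
$\langle X_\beta\colon\beta<\lambda\rangle$ list its bounded subsets. For $X\subseteq\lambda$, let
$M=(\lambda,R)$ where $R=\{(\alpha,\beta)\colon X\cap\alpha=X_\beta\}$. If $M_\delta\prec M$, then
$X\cap\delta=\bigcup\{X_\beta\colon(\alpha,\beta)\in R^{M_\delta}\text{ for some }\alpha\}$. So the
elementary version implies $\diamondsuit_\lambda$. By a theorem of Woodin, diamond can fail at a
strongly inaccessible cardinal, relative to large cardinals; see \cite{BGH}.
\end{remark}

\begin{question}\label{q}
Can clause (c) of Theorem \ref{A} be omitted?
\end{question}

A positive answer would follow if $2^\partial$ is tame for $\kappa=\aleph_0$ also when it is singular.
For guessing functions, Claim \ref{up} reduces the problem to finding a single suitable cardinal. In
particular, the theorem stated in \cite{Sh:1268}, together with Claim \ref{up}, would give the
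following without clause (c): for every $\theta$ and all large enough regular $\lambda$, some
$(\lambda,\aleph_0)$-ladder system $\bar C$ satisfies $\diamondsuit(\bar C,\theta)$.

\section{Glossary}

\S0 \underline{Introduction}:
\begin{itemize}
\item Theorem \ref{A}, Conclusion \ref{B}: the super black box for models.
\item Theorems \ref{C}, \ref{D}: partial squares, and diamond at successors of singulars.
\item Definition \ref{ladder}: coherent ladder systems, the BB-property, $\diamondsuit(\bar C,\theta)$.
\end{itemize}

\S1 \underline{Partial squares}:
\begin{itemize}
\item Definition \ref{dchain}, Claim \ref{chain}: chains, and their existence in every club.
\end{itemize}

\S2 \underline{Super black box: the cardinal $\cf(2^\partial)$}:
\begin{itemize}
\item Definition \ref{dtame}, Claim \ref{tame}: tame cardinals.
\item Main Claim \ref{main}: tameness of $2^\partial$ gives the BB-property.
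\end{itemize}

\S3 \underline{Upgrading to all larger cardinals}:
\begin{itemize}
\item Claims \ref{up}, \ref{models}: from $\sigma$ to $\lambda$, and from functions to models.
\item Remark \ref{elem}, Question \ref{q}: elementary submodels, and countable cofinality.
\end{itemize}

\end{document}
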